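\documentclass[twoside,reqno,12pt]{amsart}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gev}[1]{[\![#1]\!]}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

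\begin{document}
\title[Nonuniqueness in the optimal set]{Nonuniqueness in the optimal set for the wave equation with time-dependent potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the recovery of a time-dependent potential in the Euclidean wave equation from the lateral Dirichlet-to-Neumann map on a finite time interval. Finite speed of propagation confines the recovery to the so-called optimal set, and it has been an open problem whether the data determine the potential there. We show that they do not. In every smooth bounded domain of dimension two or higher, and for every measurement time smaller than twice the inradius, we construct two smooth real potentials that have the same Dirichlet-to-Neumann map and differ in the optimal set. The potentials are compactly supported and arbitrarily small. One of them can be taken to be zero if the other is allowed to be complex. In a ball the bound on the measurement time is sharp.
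\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

This paper concerns the recovery of a time-dependent potential in the wave equation from lateral boundary measurements made during a finite time interval. In physical terms, a medium is probed by waves sent from its boundary. One would like to find its properties at every event that these waves reach and from which an echo can return before the experiment ends. We show that this is impossible, even when the wave speed is constant and known.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain with smooth boundary, and let $0<T<\infty$. We write $Q=(0,T)\times\Omega$, $\Sigma=(0,T)\times\p\Omega$, and $\Box=\p_t^2-\Delta$. For $q\in C^\infty(\overline Q)$ and $f\in C_0^\infty(\Sigma)$, let $u\in C^\infty(\overline Q)$ solve
\[
(\Box+q)u=0\ \text{ in }Q,\qquad u|_\Sigma=f,\qquad u|_{t=0}=\p_tu|_{t=0}=0.
\]
The Dirichlet-to-Neumann map is $\Lambda_qf=\p_\nu u|_\Sigma$. By finite speed of propagation, $\Lambda_q$ depends only on the restriction of $q$ to the \emph{optimal set}
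\[
\cD=\{(t,x)\in Q:\ \dist(x,\p\Omega)<t<T-\dist(x,\p\Omega)\},
\]
see \cite[Subsection 1.1]{Kian}. Liu, Saksala, and Yan \cite[Subsection 1.1]{LSY} list the optimal recovery of time-dependent lower order coefficients from the Dirichlet-to-Neumann map as an important open problem. There are good reasons to expect uniqueness. The kernel of $\Lambda_q$ depends on $2n$ variables and $q$ on only $n+1$, the problem has no gauge, and for time-independent potentials optimal recovery is a theorem.

We say that a function $\psi$ is \emph{Gevrey} if $|\p^\alpha\psi|\le C^{1+|\alpha|}\alpha!^2$ for all $\alpha$. This class contains cutoff functions with arbitrarily small supports. Our main result is as follows.

\begin{thm}\label{thm:main}
Suppose that $\Omega$ contains a ball $B(x_0,R)$ with $R>T/2$, and that the sphere $|x-x_0|^2=R^2-T^2/4$ contains a point $x_*$ with $\dist(x_*,\p\Omega)>T/2$. Let
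\[
\cH=\{(t,x):\ |x-x_0|^2<R^2-t(T-t)\}.
\]
Let $q_0\in C_0^\infty(\cH\cap\cD)$ be a real Gevrey function, and let $\mathcal U$ be a neighborhood of zero in $C^\infty(\overline Q)$. Then for every sufficiently small $\varepsilon>0$ there are real potentials $q_1,q_2\in C_0^\infty(Q)\cap\mathcal U$ such that
\[
\Lambda_{q_1}=\Lambda_{q_2},\qquad\text{while}\qquad q_1=\varepsilon q_0\ \text{ and }\ q_2=0\ \text{ near }\supp q_0.
\]
If $q_1$ is allowed to be complex, one can take $q_2=0$ in all of $Q$.
\end{thm}

We say that \emph{the potential is determined at a point} if any two real potentials in $C^\infty(\overline Q)$ with the same Dirichlet-to-Neumann map agree at that point.

\begin{cor}\label{cor:main}
\textup{(a)} If $T<2\max_{x\in\Omega}\dist(x,\p\Omega)$, there is a nonempty open subset of $\cD$ at no point of which the potential is determined.

\textup{(b)} Let $\Omega$ be the unit ball. The potential is determined at every point of $\cD$ if and only if $T\ge2$. If $T<2$, it is determined at $(T/2,x)\in\cD$ when $1-|x|<1-\sqrt{1-T^2/4}$, and it is not determined there when $1-|x|>T^2/(8-2T)$.
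\end{cor}

Both depths in (b) equal $T^2/8+O(T^3)$, whereas $\cD$ extends to depth $T/2$. The positive statements in (b) follow from known results and are included to show sharpness. The operators in Theorem \ref{thm:main} have no first order terms, so the theorem also rules out optimal recovery of a damping coefficient and a potential, or of a one-form and a potential up to gauge.

Theorem \ref{thm:main} is deduced from a statement about a half-space. We write $x=(y,r)\in\R^{n-1}\times\R$, and $C_b^\infty$ denotes the space of smooth functions with all derivatives bounded. A solution is called retarded if it vanishes for $t\ll0$.

\begin{thm}\label{thm:half}
Let $T>0$, let $q_0\in C_0^\infty(\{r>0\})$ be a real Gevrey function, and let $\mathcal U$ be a neighborhood of zero in $C_b^\infty(\R^{1+n})$. For every sufficiently small $\varepsilon>0$ there are real $q_1,q_2\in\mathcal U$, supported in $\{r\ge0\}$, such that
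\begin{enumerate}
\item $q_1=\varepsilon q_0$ and $q_2=0$ near $\supp q_0$;
\item if $t_0\in\R$ and $F\in C_0^\infty(\{r<0,\ t>t_0\})$, then the retarded solutions of $(\Box+q_i)u_i=F$, $i=1,2$, agree in $\{r<0,\ t<t_0+T\}$.
\end{enumerate}
If $q_1$ is allowed to be complex, one can take $q_2=0$ everywhere.
\end{thm}

Our proof uses the flat geometry, and we do not treat general Riemannian metrics. We also leave open the narrow range between the two depths in Corollary \ref{cor:main}(b), and the question whether a nonzero real potential in $\cD$ can have the same data as $q=0$.

\subsection{Previous literature}

For time-independent coefficients, the boundary control method \cite{Belishev,BK} and Tataru's unique continuation theorem \cite{Tataru} give recovery in the optimal time. Eskin \cite{Eskin} extended this approach to coefficients that are analytic in time. Theorem \ref{thm:main} shows that in such results analyticity cannot be weakened to smoothness.

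Most results on smooth time-dependent coefficients reduce the problem to the light ray transform, following Stefanov \cite{St89}; see \cite{RS,RR,SY,FIKO}. On a finite cylinder this reduction uses only the light rays that enter and leave through $\Sigma$. Alexakis, Feizmohammadi, and Oksanen \cite{AFO1,AFO2} instead use unique continuation outside null cones, under curvature bounds and for large $T$. If data are also given at $t=0$ and $t=T$, the coefficients can be recovered in all of $Q$ under geometric assumptions \cite{Kian,KO,LSY}. With Cauchy data on the entire boundary of a compact region, Oksanen, Rakesh, and Salo \cite{ORS} recently determined Lorentzian metrics near the Minkowski metric, and Filippas and Oksanen \cite{FO} determined potentials in the presence of a null cone foliation. None of these results gives recovery in all of $\cD$ from $\Lambda_q$ for short times.

The counterexamples known to us are of a different kind. Liimatainen and Oksanen \cite{LO} construct non-isometric metrics with the same partial data. Oksanen and Sarkkinen \cite{OS} change the metric in a region that cannot be reached from the boundary or cannot signal to it. In Theorem \ref{thm:main} the metric is fixed, the whole lateral boundary is measured, and the potentials differ at points connected to $\Sigma$ in both time directions.

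The closest earlier constructions are the counterexamples to unique continuation of Alinhac \cite{Alinhac} and Alinhac and Baouendi \cite{AB}; see also \cite{LLZ} for a recent counterexample to observability. From \cite{Alinhac,AB} we take the idea of using shrinking layers with increasing frequencies that accumulate at a timelike hypersurface. Those constructions design a potential around one solution. Here one pair of potentials has to work for all solutions, and we do not use their results. Our iteration is of Nash--Moser type \cite{Nash,Moser}. Restrictions on the Fourier spectrum of a potential were used to obtain invisibility in a bounded frequency range in \cite{LM}, and a fixed point argument gives invisibility for finitely many directions in \cite{BCN}.

\subsection{Outline for the proof of Theorem \ref{thm:main}}

Everything behind a plane $r=\rho$ is summarized by a reflection operator acting on functions of the tangential variables $w=(t,y)$. We start with two potentials whose reflection operators differ by a tiny error. We add to both a thin layer, closer to the observer, which makes the error much smaller, and then we repeat. The difficulty is that the error is a nonlocal kernel in $2n$ variables, while a layer is a function of $n+1$ variables.

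The first ingredient is that a layer oscillating in a tangential null direction is almost invisible. It converts an incoming wave into a high-frequency wave that travels along the layer and does not reach the observer. A second oscillation turns this wave into another tangential null direction. After $n$ such flights, a final oscillation converts it back into a visible wave. We call this process a \emph{chain}. It carries information across a timelike separation, and the sum of many chains, running at different frequencies, approximates any smooth causal kernel. This overcomes the count of variables.

The second ingredient is a choice of frequencies for which the other multiple scattering terms are harmless. They are either invisible, or much smaller than the error, or the same for the two potentials. Finally, a conformal inversion takes the half-space into the region $\cH$ and gives Theorem \ref{thm:main}.

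Section \ref{sec:refl} introduces the reflection operator. In Section \ref{sec:est} we prove that the layers reflect almost nothing at high frequencies. In Section \ref{sec:layer} we construct one correcting layer. Section \ref{sec:proof} contains the iteration and the proofs of the results stated above.

\section{Definition of the Reflection Operator}\label{sec:refl}

Let $w=(t,y)\in\R^n$, let $\theta=(\tau,\eta)$ be the dual variable, and let $D=-\ii\p_w$. Then
\[
e^{-t}\Box e^{t}=p(D)-\p_r^2,\qquad p(\theta)=(1+\ii\tau)^2+|\eta|^2.
\]
Let $Z(\theta)$ be the square root of $p(\theta)$ with positive real part, and set
\[
d(\theta)=\Re Z(\theta),\qquad h(\theta)=|\tau|-|\eta|.
\]
We also write $Z$ for $Z(D)$. A wave with tangential frequency $\theta$ decays in $r$ at the rate $d(\theta)$. The next lemma shows that a high frequency is either strongly damped or quantitatively timelike.

\begin{lem}\label{lem:Z}
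We have $\Im Z=\tau/d$, $1\le d\le|Z|\le1+|\theta|$, $h\ge-d$, and
\[
|\theta|\le3d|Z|,\qquad|\theta|\le4d^2(h+2d).
\]
\end{lem}

\begin{proof}
The equation $Z^2=p$ gives $d\Im Z=\tau$ and $|\eta|^2=(d^2-1)(1+\tau^2/d^2)$. Hence $d\ge1$ and $|\eta|\le(1-\frac1{2d^2})|\tau|+d$. It follows that $|\theta|\le2|\tau|+d$ and $|\tau|\le2d^2(h+d)$. Together with $|p|\le1+|\theta|^2$, these give all the claims.
\end{proof}

Let $\cA$ be the Banach algebra of operators
\[
X=\sum_ke^{\ii k\cdot w}X_k(D),\qquad\|X\|=\sum_k\|X_k\|_{L^\infty}<\infty,
\]
where $k$ runs over a countable subset of $\R^n$. The $k$-th term takes the \emph{incoming} frequency $\theta$ to the \emph{outgoing} frequency $\theta+k$, and its kernel is $e^{\ii k\cdot w}\check X_k(w-w')$. We call $X$ \emph{real} if it commutes with complex conjugation. We say that $X$ is \emph{supported in} a closed set if every $\check X_k$ is. Let
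\[
\cC_\ell=\{t\ge(|y|^2+\ell^2)^{1/2}\},\qquad\ell\ge0.
\]
We call $X$ \emph{causal} if it is supported in $\cC_0$. Supports of causal operators add under composition. Thus the operators supported in $\cC_\ell$, or in $\cC_0\cap\{t\ge t_0\}$, form closed ideals in the algebra of causal operators.

For $\mu\ge e$ we define a weight and a norm by
\[
W_\mu(x)=\exp\big(\log^2\max(x,\mu)-\log^2\mu\big),\qquad
\|X\|_\mu=\sum_k\big\|W_\mu\big(\max(|\theta|,|\theta+k|)\big)X_k(\theta)\big\|_{L^\infty}.
\]
This norm is submultiplicative, dominates $\|X\|$, and decreases as $\mu$ grows. Let $\Pi_\nu$ be the Fourier multiplier by the indicator function of $\{|\theta|\le\nu\}$. Then
\begin{equation}\label{eq:W}
\|X-\Pi_\nu X\Pi_\nu\|\le\frac{\|X\|_\mu}{W_\mu(\nu)},\qquad W_\mu(x+u)\le W_\mu(x)\exp\big(\log^2(e+u)\big),\quad u\ge0.
\end{equation}
The second inequality follows from the concavity of $\log^2$ on $[e,\infty)$. If $\psi$ is a test function of $w$ or of $t$, we write $\psi\odot X$ for the operator obtained by multiplying each $\check X_k$ by $\psi$. This convolves each $X_k$ with a constant multiple of $\hat\psi$, so $\|\psi\odot X\|\le\|\hat\psi\|_{L^1}\|X\|$.

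The inverse $g$ of $p(D)-\p_r^2$ on $L^2(\R^{1+n})$ has norm at most one. It is the retarded solution operator of $\Box$ conjugated by $e^t$, and its kernel in $r$ is $g(r-r')$, where
\[
g(r)=(2Z)^{-1}e^{-|r|Z}.
\]
By finite speed of propagation $g(r)$ is supported in $\cC_{|r|}$, and so is $e^{-rZ}=-2g'(r)$ for $r>0$. The multiplier $Z=2p(D)g(0)$ is unbounded, but its kernel is also supported in $\cC_0$.

We consider potentials $q=\sum_kq_k(r)e^{\ii k\cdot w}$ with
\[
\|q\|:=\sum_k\big(\|q_k\|_{L^1}+\|q_k\|_{L^\infty}\big)\le\tfrac12 .
\]
The Born series $G_q=\sum_{M\ge0}(-1)^Mg(qg)^M$ converges on $L^2$, and it is the conjugated retarded solution operator of $\Box+q$. Its kernel $G_q(r,r')$ converges in $\cA$. If $q$ is supported in $\{r\ge\rho\}$, its \emph{reflection operator} at $\rho$ is
\begin{equation}\label{eq:S}
\cS(q,\rho)=\sum_{M\ge1}(-1)^M\int(2Z)^{-1}e^{-(r_M-\rho)Z}q(r_M)g(r_M-r_{M-1})\cdots q(r_1)e^{-(r_1-\rho)Z}\,dr_1\cdots dr_M.
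\end{equation}
It is causal, it is real if $q$ is, and it depends continuously on $q$. With $S=\cS(q,\rho)$, we have for $r,r'\le\rho$
\begin{equation}\label{eq:GS}
G_q(r,r')=G^S(r,r'):=g(r-r')+e^{-(\rho-r)Z}S(2Z)^{-1}e^{-(\rho-r')Z}.
\end{equation}

Now let $\rho'<\rho$, and let $v$ be a potential supported in $\{\rho'\le r\le\rho\}$. For $X\in\cA$ we write
\[
X^r=e^{-(\rho-r)Z}Xe^{-(\rho-r)Z},\qquad U(r)=e^{-(r-\rho')Z}.
\]
If $\|q\|+\|v\|\le\frac12$, then $G_{q+v}=\sum_M(-1)^MG_q(vG_q)^M$. Evaluating at $r=r'=\rho'$ gives $\cS(q+v,\rho')=\Phi(S,v)$, where
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi(S,v)=S^{\rho'}+\sum_{M\ge1}(-1)^M\int&U(r_M)(1+S^{r_M})(2Z)^{-1}v(r_M)G^S(r_M,r_{M-1})\cdots\\
&\cdots G^S(r_2,r_1)v(r_1)(1+S^{r_1})U(r_1)\,dr_1\cdots dr_M.
\end{aligned}
\end{equation}
We use \eqref{eq:Phi} as a definition whenever $\|S\|\le1$ and $\|v\|\le\frac12$. The $M$-th term has norm at most $2\|v\|^M$, and
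\begin{equation}\label{eq:Lip}
\|\Phi(S,v)-\Phi(\tilde S,v)-(S-\tilde S)^{\rho'}\|\le C\|v\|\,\|S-\tilde S\|.
\end{equation}
If $S$ and $\tilde S$ are causal and $S-\tilde S$ lies in one of the ideals above, then so does $\Phi(S,v)-\Phi(\tilde S,v)$.

\section{Estimates for Oscillating Layers}\label{sec:est}

The purpose of this section is to show that the reflection operator keeps its rapid decay at high frequencies when we add a layer whose frequencies are almost null or spacelike.

\subsection{One term of the Born series}

For $v\in C_0^\infty(\R)$ and $s>0$, let
\[
\gev v_s=\sup_{N\ge0}\frac{\|\p_r^Nv\|_{L^1}}{s^NN!^2}.
\]

\begin{lem}\label{lem:term}
Let $v_1,\dots,v_M$ be supported in $[\rho+\ell,\infty)$, and let $\gamma=\gamma_1+\dots+\gamma_M\in\R^n$. Let $e^{\ii\gamma\cdot w}b(D)$ be the integral in \eqref{eq:S} with each $q(r_a)$ replaced by $v_a(r_a)e^{\ii\gamma_a\cdot w}$. Write $Z,d$ for the values at $\theta$, and $Z',d'$ for the values at $\theta'=\theta+\gamma$. Then, with absolute constants $C,c>0$,
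\begin{align}
|b(\theta)|&\le C2^M\exp\big(-\ell(d+d')-c(|Z+Z'|/s)^{1/2}\big)\prod_a\gev{v_a}_s,\label{eq:term1}\\
\max(|\theta|,|\theta'|)&\le3(d+d')|Z+Z'|+4(d+d')^2\big(h(\gamma)_++3(d+d')\big).\label{eq:term2}
\end{align}
\end{lem}

\begin{proof}
A common translation of $r_1,\dots,r_M$ leaves the factors $g$ unchanged. Its generator multiplies $e^{-(r_M-\rho)Z'-(r_1-\rho)Z}$ by $-(Z+Z')$. Integrating by parts $N$ times, we get
\[
|Z+Z'|^N|b(\theta)|\le e^{-\ell(d+d')}\sum_{N_1+\dots+N_M=N}N!\prod_a\frac{\|\p^{N_a}v_a\|_{L^1}}{N_a!}
\le e^{-\ell(d+d')}2^{M+N}s^NN!^2\prod_a\gev{v_a}_s .
\]
Optimizing in $N$ gives \eqref{eq:term1}.

If $\tau\tau'\ge0$, then $Z$ and $Z'$ lie in the same quadrant, so $|Z|,|Z'|\le|Z+Z'|$. If $\tau\tau'<0$, then $h(\theta)+h(\theta')\le h(\gamma)$, so $h(\theta)\le h(\gamma)+d'$ and $h(\theta')\le h(\gamma)+d$. In both cases \eqref{eq:term2} follows from Lemma \ref{lem:Z}.
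\end{proof}

\subsection{Choice of parameters}

Let $A=4n+4$ and $B=8n+5$. For an integer $j$ we set
\[
\ell_j=j^{-2},\quad\rho_j=3\sum_{i\ge j}\ell_i,\quad\mu_j=\exp(j^A),\quad\lambda_j=\exp(j^B),\quad\delta_j=(\lambda_1\cdots\lambda_{j-1})^{-1/2}.
\]
At stage $j$ the error has size $\delta_j$ and lives essentially at frequencies below $\mu_j$. The new layer oscillates at frequencies of about $\lambda_j$.

In the rest of this section and in Section \ref{sec:layer}, $j$ is large and we drop it from $\ell,\rho,\mu,\lambda,\delta$. Constants depend only on $n$, and $o(1)$ refers to $j\to\infty$. We write
\begin{gather*}
\rho'=\rho_{j+1},\qquad I=[\rho'+\ell,\rho-\ell],\qquad\mu'=\mu_{j+1},\qquad\mu''=\mu_{j+2},\\
\nu=\mu^{2/3}(\mu')^{1/3},\qquad\nu_1=\mu^{1/3}(\mu')^{2/3},\qquad\beta=\delta^{1/(n+1)},\qquad\beta_1=\beta\lambda^{n+1}.
\end{gather*}
Since $A+4n=B-1$ and $2A-1=B+2$, we have
\begin{gather}
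\frac\nu\mu=\frac{\nu_1}\nu=\frac{\mu'}{\nu_1}\ge\exp(j^{A-1}),\qquad(\mu'')^{j^{4n}}=\lambda^{o(1)},\qquad\lambda^{-j}\le\delta\le\lambda^{-cj},\label{eq:par1}\\
\log^2\nu-\log^2\mu\ge j^{B+2},\qquad W_\mu(\nu)\ge\delta^{-2},\qquad W_{\mu'}(\mu''/2)\ge\delta^{-2}.\label{eq:par2}
\end{gather}
In particular, $\beta_1\le\lambda^{-cj}$ with a smaller $c>0$.

We say that a cutoff function is \emph{Gevrey at scale $\ell$} if its derivatives of order $N$ are bounded by $C(C/\ell)^NN!^2$. Let $T_j=1+\rho_j$. Choose a real function $\chi_j\in C_0^\infty((-2,T_{j-1}))$, Gevrey at scale $\ell_j$, which equals one on $[-1,T_j]$. Then $|\hat\chi_j(\tau)|\le C\exp(-c(\ell_j|\tau|)^{1/2})$. Since $\log^2(e+u)\le C+u^{1/4}$, it follows from \eqref{eq:W} that
\begin{equation}\label{eq:chi}
\|\chi_j\odot X\|\le e^{Cj}\|X\|,\qquad\|\chi_j\odot X\|_{\tilde\mu}\le e^{Cj}\|X\|_{\tilde\mu}\quad\text{for all }\tilde\mu\ge e.
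\end{equation}

\subsection{The high-frequency estimate}

\begin{defn}\label{def:layer}
An \emph{admissible layer} is a countable sum $v=\sum_\sigma v_\sigma(r)e^{\ii\gamma_\sigma\cdot w}$ such that
\begin{enumerate}
\item $\supp v_\sigma\subset I$, $|\gamma_\sigma|\le\lambda^2$, and $\sum_\sigma\gev{v_\sigma}_{\nu_1}\le\beta_1$;
\item if $\gamma$ is a sum of at most $M\le\mu'/4$ of the frequencies $\gamma_\sigma$, with repetitions allowed, then $h(\gamma)\le12M(\nu_1+|\gamma|/\mu')$.
\end{enumerate}
The terms of the sum are called \emph{letters}.
\end{defn}

\begin{prop}\label{prop:high}
Let $j$ be large, let $v$ be an admissible layer, and let $\|S\|_\mu\le1$. Then
\[
\|\Phi(S,v)\|_{\mu'}\le\|S\|_\mu+C\beta_1 .
\]
\end{prop}

\begin{proof}
The term $S^{\rho'}$ contributes at most $\|S\|_\mu$. We expand the $M$-th integral in \eqref{eq:Phi} into \emph{elementary terms}. From each factor $v$ we choose one letter. From each of the $M+1$ factors $1+S^{r_M}$, $G^S$, $1+S^{r_1}$ we choose either the part without $S$ or the part containing one coefficient $S_k$. Let $b(\theta)$ be the symbol of an elementary term, $\theta'$ its outgoing frequency, and $x=\max(|\theta|,|\theta'|)$. We claim that
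\begin{equation}\label{eq:elem}
W_{\mu'}(x)|b(\theta)|\le C(2e)^M\prod\gev{v_\sigma}_{\nu_1}\prod\|e^{\ii k\cdot w}S_k(D)\|_\mu,
\end{equation}
where the products run over the chosen letters and coefficients. Summing \eqref{eq:elem} gives at most $C\sum_{M\ge1}(2e\beta_1)^M2^{M+1}\le C\beta_1$, which proves the proposition. We shall use that
\begin{equation}\label{eq:largeY}
\log^2(19\lambda^2Y^3)\le\ell Y\qquad\text{for }Y\ge Y_0:=j^{2B+3}.
\end{equation}

\emph{Case 1: No coefficient of $S$ is chosen.} Let $Y=M+d+d'+(|Z+Z'|/\nu_1)^{1/2}$ and $\gamma=\theta'-\theta$. By Lemma \ref{lem:term},
\[
|b(\theta)|\le C(2e)^Me^{-\ell Y}\prod\gev{v_\sigma}_{\nu_1},\qquad x\le3\nu_1Y^3+4Y^2(h(\gamma)_++3Y).
\]
It is enough to show that $W_{\mu'}(x)\le e^{\ell Y}$. If $Y\ge Y_0$, we use $h(\gamma)\le Y\lambda^2$ to get $x\le19\lambda^2Y^3$, and apply \eqref{eq:largeY}. If $Y<Y_0$, Definition \ref{def:layer}(2) gives $h(\gamma)\le12Y(\nu_1+2x/\mu')$. By \eqref{eq:par1} the term containing $x$ can be absorbed. Thus $x\le C\nu_1Y_0^3\le\mu'$, and $W_{\mu'}(x)=1$.

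\emph{Case 2: Some coefficient of $S$ is chosen.} Let $Y=M+d+d'$. The two factors $U$ give $|b(\theta)|\le e^Me^{-\ell Y}\prod\|v_\sigma\|_{L^1}\prod|S_k|$, where each $S_k$ is evaluated at its incoming frequency. Let $\theta_1$ be the outgoing frequency of the last coefficient of $S$ to act. We shall show that
\begin{equation}\label{eq:transm}
W_{\mu'}(|\theta'|)\le e^{\ell Y}W_\mu(|\theta_1|).
\end{equation}
The same argument compares $\theta$ with the incoming frequency of the first coefficient, and \eqref{eq:elem} follows.

The difference $\gamma=\theta'-\theta_1$ is a sum of at most $M$ frequencies $\gamma_\sigma$, so $|\theta'|\le|\theta_1|+Y\lambda^2$. If $Y\ge Y_0$, then \eqref{eq:transm} follows from \eqref{eq:W} and \eqref{eq:largeY}. Let $Y<Y_0$. We have
\[
h(\theta')\le h(\gamma)+2|\theta_1|\le12Y\big(\nu_1+(|\theta'|+|\theta_1|)/\mu'\big)+2|\theta_1|.
\]
Lemma \ref{lem:Z} and absorption give $|\theta'|\le CY_0^3(\nu_1+|\theta_1|)$. If $|\theta_1|\le\nu_1$, then $|\theta'|\le\mu'$ and we are done. Otherwise it suffices to prove that $\log^2|\theta'|-\log^2|\theta_1|\le\log^2\mu'-\log^2\mu$, whenever $|\theta'|>|\theta_1|$. The right-hand side is at least $j^{B+2}$ by \eqref{eq:par2}. If $|\theta_1|\le\lambda^3$, the left-hand side is at most $Cj^B\log j$, because $|\theta'|\le CY_0^3|\theta_1|$. If $|\theta_1|>\lambda^3$, it is at most one, because $|\theta'|\le|\theta_1|+Y_0\lambda^2$. This proves \eqref{eq:transm} and the proposition.
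\end{proof}

\section{Construction of a Correcting Layer}\label{sec:layer}

This section is devoted to the inductive step.

\begin{prop}\label{prop:step}
The following holds for all sufficiently large $j$. Let $S_1,S_2\in\cA$ be real and causal, with
\[
\|S_1\|_\mu,\ \|S_2\|_\mu\le\tfrac1{16},\qquad\|\chi_j\odot(S_1-S_2)\|\le\delta_j.
\]
Then there are real admissible layers $v_1,v_2$ such that
\[
\big\|\chi_{j+1}\odot\big(\Phi(S_1,v_1)-\Phi(S_2,v_2)\big)\big\|\le\delta_{j+1}.
\]
If $S_2=0$ and $S_1$ is not assumed to be real, the same estimate holds with $v_2=0$ and a complex admissible layer $v_1$.
\end{prop}

We call the two statements the real case and the complex case, and prove them together in the following subsections. We write $X\approx Y$ if $\|X-Y\|\le\delta\lambda^{-1+o(1)}$. Let $\cJ$ be the ideal of causal operators supported in $\{t\ge T_j\}$. Note that $\chi_{j+1}\odot J=0$ for $J\in\cJ$.

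\subsection{The kernel to be imitated}

Put $S=S_2$ and $E=\chi_j\odot(S_1-S_2)$. Then $E$ is causal, and
\[
S_1-(S+E)\in\cJ,\qquad\|E\|\le\delta,\qquad\|E\|_\mu\le e^{Cj}.
\]
Choose real cutoffs $\varphi_1\in C_0^\infty(I)$ and $\ell\varphi$, Gevrey at scale $\ell$, such that $\int\varphi=1$ and $\varphi_1=1$ on $\supp\varphi$. Define
\[
K(r)=2\varphi(r)\,Z\,(1+S^r)^{-1}E^r(1+S^r)^{-1}.
\]
This operator belongs to $\cA$, since the factor after $Z$ has a finite weighted norm. It is supported in $\cC_\ell$, since $\rho-r\ge\ell$ on $I$. It has been chosen so that
\begin{equation}\label{eq:target}
\int U(r)(1+S^r)(2Z)^{-1}K(r)(1+S^r)U(r)\,dr=E^{\rho'}.
\end{equation}
Thus the nonlocal interaction $K$ would remove the error at first order in \eqref{eq:Phi}. Our task is to imitate it by a potential.

Let $\tilde S=\Pi_\nu S\Pi_\nu$ and $\tilde E=\Pi_\nu E\Pi_\nu$, and define $\tilde K(r)$ like $K(r)$ but with $\tilde S,\tilde E$. Then $\tilde K=\Pi_\nu\tilde K\Pi_\nu$. By \eqref{eq:W} and \eqref{eq:par2},
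\begin{equation}\label{eq:trunc}
\|S-\tilde S\|+\|E-\tilde E\|+\sup_r\|K(r)-\tilde K(r)\|\le\delta^2\lambda^{o(1)}.
\end{equation}
For the last term we used $|Z|\le1+|\theta|$ and the fact that $(1+x)/W_\mu(x)$ decreases for $x\ge\nu$.

If $|\theta|\le\nu$ and the complex number $r$ is within distance $1/(4\nu)$ of $I$, then $|e^{-(\rho-r)Z(\theta)}|\le2$. By the Neumann series, $\tilde K(r)=\varphi(r)K^0(r)$, where $K^0$ is holomorphic in this neighborhood of $I$ and
\begin{equation}\label{eq:hol}
\sum_k\sup_r\|K^0_k(\cdot\,;r)\|_{L^\infty}\le C\nu\delta .
\end{equation}

\subsection{Decomposition along null directions}

\begin{lem}\label{lem:cones}
There are at most $Cj^{4n}$ real functions $\psi_\kappa\in C_0^\infty(\{t<2\})$, Gevrey at scale $\ell^2$ and with supports of diameter at most $\ell^2$, whose sum $\Psi$ equals one near $\cC_\ell\cap\{t\le3/2\}$. For each $\kappa$ there are null vectors $L_{\kappa,a}=(1,\omega_{\kappa,a})$, $a=1,\dots,n$, such that $\supp\psi_\kappa$ lies in the open cone that they generate, and
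\begin{equation}\label{eq:angles}
1-\omega_{\kappa,a}\cdot\omega_{\kappa,a'}\ge c\ell^{2n}\qquad\text{for }a\ne a'.
\end{equation}
\end{lem}

\begin{proof}
Let $\omega_1,\dots,\omega_n$ be the vertices of a regular simplex inscribed in the unit sphere of $\R^{n-1}$. The cone generated by the vectors $(1,\omega_a)$ contains a ball centered at $e_0=(1,0)$. Every $w_0\in\cC_\ell\cap\{t\le3/2\}$ is the image of $\varrho e_0$, for some $\varrho\ge\ell$, under a Lorentz boost that has norm at most $3/\varrho$, as does its inverse. The boosted cone therefore contains the ball of radius $c\ell^2$ centered at $w_0$. We normalize its generators to have time component one. Their determinant is then at least $c\ell^n$ in modulus, which implies \eqref{eq:angles}. Finally, take a Gevrey partition of unity of $\R^n$ associated with a lattice whose mesh is a small multiple of $\ell^2$, and keep the functions whose supports meet $\cC_\ell\cap\{t\le3/2\}$.
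\end{proof}

Let $L_\kappa$ be the matrix with columns $L_{\kappa,a}$. The time component of $L_\kappa s$ is $s_1+\dots+s_n$. Hence
\[
F_{\kappa,k}(s,r)=|\det L_\kappa|\,e^{s_1+\dots+s_n}\,\psi_\kappa(L_\kappa s)\,\varphi(r)\,\check K^0_k(L_\kappa s;r)
\]
is supported in $s\in(0,2)^n$. We expand its $2\pi$-periodization in $s$ as $\sum_{m\in\Z^n}f_{\kappa,m,k}(r)e^{-\ii m\cdot s}$. Since $K^0_k$ is supported in $|\theta|\le\nu$, the derivatives of order $N$ of $\check K^0_k$ are bounded by $C\nu^{n+N}\|K^0_k\|_{L^\infty}$. Integration by parts in $s$, Cauchy's estimates in $r$, and \eqref{eq:hol} give
\begin{equation}\label{eq:f}
\sum_k\gev{f_{\kappa,m,k}}_{\nu_1}\le\delta\lambda^{o(1)}\exp\big(-c(|m|/\nu)^{1/2}\big).
\end{equation}
Only frequencies $|k|\le2\nu$ occur. Define
\[
f_{\kappa,m}(w,r)=\sum_kf_{\kappa,m,k}(r)e^{\ii k\cdot w},\qquad\Theta_{\kappa,m}=\prod_{a=1}^n\big(1+\ii(L_{\kappa,a}\cdot D+m_a)\big)^{-1},
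\]
and
\begin{equation}\label{eq:V}
V(r)=\sum_\kappa\sum_{|m|\le\nu_1}\big(f_{\kappa,m}\Theta_{\kappa,m}+(-1)^n\Theta_{\kappa,-m}f_{\kappa,m}\big).
\end{equation}

\begin{lem}\label{lem:V}
Uniformly in $r$ we have $V(r)\approx K(r)+J(r)$, where $J(r)\in\cJ$. The operators $V(r)$ and $J(r)$ have norms at most $\delta\lambda^{o(1)}$.
\end{lem}

\begin{proof}
We have $\|\Theta_{\kappa,m}\|\le1$. By \eqref{eq:f} and \eqref{eq:par1}, $\|V(r)\|\le\delta\lambda^{o(1)}$, and extending the sum to all $m\in\Z^n$ changes $V(r)$ by at most $\delta^2$. The convolution kernel of $\Theta_{\kappa,m}$ is supported in the cone $L_\kappa[0,\infty)^n$, and at the point $L_\kappa s$ of this cone it equals
\[
|\det L_\kappa|^{-1}e^{-(s_1+\dots+s_n)}e^{-\ii m\cdot s}.
\]
Therefore the sum of $f_{\kappa,m}\Theta_{\kappa,m}$ over all $m$ is $\psi_\kappa\odot\tilde K(r)$ plus the contribution of the other periodic copies of $F_{\kappa,k}$ in $[0,\infty)^n$. That contribution is causal and supported in $\{t\ge2\pi\}$. The kernel of the sum of $\Theta_{\kappa,-m}f_{\kappa,m}$ contains as a factor the periodization of $F_{\kappa,k}$ evaluated at $-s$, which vanishes for $s\in[0,2]^n$. This sum is thus causal and supported in $\{t\ge2\}$.

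Hence $V(r)\approx\Psi\odot\tilde K(r)$ modulo $\cJ$. Since $\|\hat\Psi\|_{L^1}\le Cj^{4n}$, we get $\Psi\odot\tilde K(r)\approx\Psi\odot K(r)$ from \eqref{eq:trunc}. Finally, $\Psi\odot K(r)-K(r)\in\cJ$, because $K(r)$ is supported in $\cC_\ell$ and $T_j\le3/2$. The bound on $J(r)$ follows from those on $V(r)$ and $K(r)$.
\end{proof}

\subsection{Definition of the layers}

We first choose positive integers $N_m$, indexed by $m\in\Z^n$ with $|m|\le\nu_1$, such that for integers $x_m$
\begin{equation}\label{eq:Sidon}
\sum_mx_mN_m=0\ \text{ and }\ \sum_m|x_m|\le n+1\quad\Longrightarrow\quad x_m=0\text{ for all }m.
\end{equation}
If the $N_m$ are chosen one at a time, each choice has to avoid at most $\nu_1^C$ values. We can thus arrange that $N_*=\max_mN_m\le\nu_1^C$. Let $P=N_*\mu'$, and enumerate the pairs $(\kappa,a)$ by integers $1\le\iota(\kappa,a)\le Cj^{4n}$.

A \emph{channel} is a pair $\alpha=(\kappa,m)$ with $|m|\le\nu_1$. There are $\lambda^{o(1)}$ channels. For $a=1,\dots,n$ we put
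\[
\zeta_{\kappa,a}=(1,-\omega_{\kappa,a}),\qquad\lambda_{\alpha,a}=N_m\lambda P^{\iota(\kappa,a)},\qquad\xi_{\alpha,a}=\lambda_{\alpha,a}\zeta_{\kappa,a}+m_ae_0,
\]
and we set $\xi_{\alpha,0}=0$. By \eqref{eq:par1}, $\lambda\le\lambda_{\alpha,a}\le\lambda^{1+o(1)}$. The covectors $\zeta_{\kappa,a}$ are null, and for real $z$
\begin{equation}\label{eq:pshift}
p(\theta+z\zeta_{\kappa,a})=p(\theta)+2\ii z(1+\ii L_{\kappa,a}\cdot\theta).
\end{equation}
Define
\begin{align*}
v^0&=\beta\varphi_1(r)\sum_\alpha\sum_{a=0}^{n-1}e^{\ii(\xi_{\alpha,a+1}-\xi_{\alpha,a})\cdot w},\\
v^1&=c_0\beta^{-n}\sum_\alpha\Big(\prod_{a=1}^n2\ii\lambda_{\alpha,a}\Big)f_\alpha(w,r)e^{-\ii\xi_{\alpha,n}\cdot w}.
\end{align*}
In the real case we take
\[
v_1=2\Re(v^0+v^1),\qquad v_2=2\Re(v^0-v^1),\qquad c_0=(-1)^n/4.
\]
In the complex case we take $v_1=v^0+v^1$, $v_2=0$, and $c_0=(-1)^n$.

Every letter has a channel, a \emph{position} $a\in\{0,\dots,n\}$, and a sign. The letters of $v^1$ are given position $n$ and are called \emph{terminal}. They carry the additional index $k$. The sign is minus for the letters that arise by complex conjugation, and plus for the others. A \emph{word} is a finite sequence of letters, and its frequency is the sum of their frequencies. A \emph{chain} is a word of $n+1$ letters that have the same channel and sign and occupy all the positions, in any order.

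\begin{lem}\label{lem:words}
The layers $v_1,v_2$ are admissible. Suppose that a nonempty word has at most $n+1$ letters and that its frequency has modulus at most $2\mu''$. In the real case, the word is a chain or contains an even number of terminal letters. In the complex case it is a chain.
\end{lem}

\begin{proof}
Since $\delta=\beta^{n+1}$, \eqref{eq:f} shows that the sum in Definition \ref{def:layer}(1) is at most $\beta\lambda^{n+o(1)}\le\beta_1$. The other conditions in (1) are clear.

Consider a word with $M\le\mu'/4$ letters and frequency $\gamma$. Let $x_{\alpha,a}$ be the number of its letters of channel $\alpha$ and position $a$, counted with signs. Then $|\gamma-\bar\gamma|\le2M\nu_1$, where
\[
\bar\gamma=\sum_{\kappa,a}n_{\kappa,a}\lambda P^{\iota(\kappa,a)}\zeta_{\kappa,a},\qquad n_{\kappa,a}=\sum_m\big(x_{(\kappa,m),a-1}-x_{(\kappa,m),a}\big)N_m.
\]
The $n_{\kappa,a}$ are integers with $|n_{\kappa,a}|\le MN_*$. If they all vanish, then $h(\gamma)\le2M\nu_1$. Otherwise, let $\gamma_*$ be the nonzero term of $\bar\gamma$ with the largest $\iota$. Summing a geometric series, we find
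\[
|\bar\gamma-\gamma_*|\le\frac{2M}{\mu'}|\gamma_*|\le\frac12|\gamma_*|.
\]
Hence $|\gamma_*|\le2|\gamma|+4M\nu_1$. Since $h(\gamma_*)=0$ and $h$ is Lipschitz with constant $\sqrt2$, condition (2) of Definition \ref{def:layer} follows. We also see that $|\bar\gamma|\ge\lambda$ in this case.

Now let $M\le n+1$ and $|\gamma|\le2\mu''$. By the last observation, all $n_{\kappa,a}$ vanish. Then \eqref{eq:Sidon} shows that $x_{\alpha,a}=x_\alpha$ is independent of $a$. Thus $(n+1)\sum_\alpha|x_\alpha|\le M$. If some $x_\alpha$ is nonzero, the word is a chain. If all are zero, there are equally many terminal letters of each sign. The latter cannot happen for a nonempty word in the complex case, where all signs are plus.
\end{proof}

\subsection{Contribution of the chains}

Let $\Pi=\Pi_{\mu''}$ and $\Xi=\Phi(S,v_1)-\Phi(S,v_2)$.

\begin{lem}\label{lem:chains}
There is $J_1\in\cJ$ with $\|J_1\|\le1$ such that $\Pi\,\Xi\,\Pi\approx\Pi(-E^{\rho'}+J_1)\Pi$.
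\end{lem}

\begin{proof}
\emph{Step 1: Reduction to chains.} By \eqref{eq:Lip} and \eqref{eq:trunc} we may replace $S$ by $\tilde S$. We expand \eqref{eq:Phi} into elementary terms as in the proof of Proposition \ref{prop:high}. The terms with $M\ge n+2$ have total norm at most $C\beta_1^{n+2}\le\delta\lambda^{-1}$. In the real case, the terms with an even number of terminal letters cancel in $\Xi$, and the others are doubled.

Consider a remaining term. The coefficients of $\tilde S$ that occur in it divide its letters into words, within which consecutive letters are joined by $g$. Each of these words begins and ends at a factor $\Pi$ or $\tilde S$. If the term is nonzero, the frequency of each word therefore has modulus at most $2\mu''$. In the real case one of the words has an odd number of terminal letters. So in both cases Lemma \ref{lem:words} shows that one of the words is a chain, and this chain uses up all the letters. Hence
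\begin{equation}\label{eq:onlychains}
\Pi\,\Xi\,\Pi\approx c_1\,\Pi\iint U(r)(1+\tilde S^r)(2Z)^{-1}\,\Gamma(r,r')\,(1+\tilde S^{r'})U(r')\,dr\,dr'\,\Pi.
\end{equation}
Here $\Gamma$ is the sum, over all chains of $v_1$, of the products of their $n+1$ letters joined by $n$ factors $g$. The constant is $c_1=2(-1)^{n+1}$ in the real case and $c_1=(-1)^{n+1}$ in the complex case.

\emph{Step 2: Only two orders of a chain matter.} Fix a chain of channel $\alpha=(\kappa,m)$ with plus sign. Let $\theta$ be the frequency that enters it, so that $|\theta|\le\mu''$. In \eqref{eq:onlychains} the chain acts on a function of $r'$ whose $C^2(I)$ norm is at most $\lambda^{o(1)}$, times the size of the coefficient of $1+\tilde S$ involved. The result is integrated over $I$ against a bounded function. It therefore suffices to estimate the chain as an operator from $H^2$ to $L^2$ in the variable $r$. On $H^2$ and on $L^2$, multiplication by the amplitude of a nonterminal letter has norm at most $\beta\lambda^{o(1)}$. The norms of the terminal amplitudes add up to at most $\beta^{-n}\delta\lambda^{n+o(1)}$. So the amplitudes contribute at most $\delta\lambda^{n+o(1)}$ in total.

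After some but not all of the letters have acted, the frequency is
\[
\theta^\flat+\sum_{a\in O}\pm\lambda_{\alpha,a}\zeta_{\kappa,a},\qquad|\theta^\flat|\le2\mu''.
\]
Here $O$ is the nonempty set of those $a\in\{1,\dots,n\}$ for which exactly one of the positions $a-1$ and $a$ has been used. The next factor is $g=(p-\p_r^2)^{-1}$, with $p$ evaluated at this frequency. The numbers $\lambda_{\alpha,a}$, $a\in O$, are separated by factors of at least $P$, so $|\Im p|\ge\lambda$. Thus $g$ has norm at most $\lambda^{-1}$ on $L^2$ and on $H^2$.

Suppose that $O$ has at least two elements, and let $a,a'$ be those with the two largest $\lambda_{\alpha,a}$. The term $2\lambda_{\alpha,a}\lambda_{\alpha,a'}(1-\omega_{\kappa,a}\cdot\omega_{\kappa,a'})$ then dominates $|\Re p|$, by \eqref{eq:angles} and because $P$ and $\lambda/\mu''$ exceed every power of $j$. Hence $|p|\ge\lambda^{2-o(1)}$. The identity $g=p^{-1}(1+g\p_r^2)$ gives $\|g\|_{H^2\to L^2}\le\lambda^{-2+o(1)}$. The chains in which this happens at least once contribute at most
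\[
\delta\lambda^{n+o(1)}\cdot\lambda^{-(n-1)}\cdot\lambda^{-2+o(1)}=\delta\lambda^{-1+o(1)}.
\]
The set $O$ has one element exactly when the used positions form an initial or a final segment of $\{0,\dots,n\}$. So only the orders $0,1,\dots,n$ and $n,n-1,\dots,0$ remain.

\emph{Step 3: Evaluation of the two remaining orders.} In the order $0,\dots,n$ the intermediate frequencies are $\theta+\xi_{\alpha,a}$. By \eqref{eq:pshift}, the corresponding propagator is
\[
g=\big(z_a+p(\theta+m_ae_0)-\p_r^2\big)^{-1},\qquad z_a=2\ii\lambda_{\alpha,a}\big(1+\ii(L_{\kappa,a}\cdot\theta+m_a)\big).
\]
Since $|z_a|\ge\lambda$, the resolvent identity gives $\|g-z_a^{-1}\|_{H^2\to L^2}\le\lambda^{-2+o(1)}$. We replace the $n$ propagators by the scalars $z_a^{-1}$, one at a time. As in Step 2, the total error is at most $\delta\lambda^{-1+o(1)}$. The result is local in $r$. Since $\varphi_1=1$ on $\supp\varphi$, it equals $c_0f_\alpha\Theta_{\kappa,m}$ after summation over $k$.

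In the order $n,\dots,0$ the intermediate frequencies are $\theta+k-\xi_{\alpha,a}$. The same argument applies with $z_a=-2\ii\lambda_{\alpha,a}(1+\ii(L_{\kappa,a}\cdot(\theta+k)-m_a))$, and gives $c_0(-1)^n\Theta_{\kappa,-m}f_\alpha$. By \eqref{eq:V}, the chains with plus sign therefore add up to $c_0V(r)$. Those with minus sign give the conjugate operator $c_0\overline{V(r)}$.

\emph{Step 4: Conclusion.} We have shown that $c_1\Gamma(r,r')$ in \eqref{eq:onlychains} can be replaced by an operator that is local in $r$. This operator is $-\frac12(V(r)+\overline{V(r)})$ in the real case and $-V(r)$ in the complex case. In the real case $K(r)$ is real. So in both cases Lemma \ref{lem:V} shows that the operator is $\approx-K(r)$ modulo an element of $\cJ$ of norm at most $\delta\lambda^{o(1)}$. We change $\tilde S$ back to $S$ by \eqref{eq:trunc}. Since $S$ is causal and $\cJ$ is an ideal, the lemma now follows from \eqref{eq:target}.
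\end{proof}

\subsection{End of the proof of Proposition \ref{prop:step}}

Let $X=\Phi(S_1,v_1)-\Phi(S_2,v_2)$ and $\chi=\chi_{j+1}$. The difference $\Phi(S_1,v_1)-\Phi(S+E,v_1)$ belongs to $\cJ$ and has bounded norm. By \eqref{eq:Lip},
\[
\Phi(S+E,v_1)\approx\Phi(S,v_1)+E^{\rho'}.
\]
In view of Lemma \ref{lem:chains}, the terms $E^{\rho'}$ cancel. So there is $J_2\in\cJ$ with $\|J_2\|\le C$ such that
\[
Y:=\Pi(X-J_2)\Pi\approx0.
\]
It remains to remove the projections. Let $\Pi^\flat=\Pi_{\mu''/2}$. The operator $X_0=X-J_2-Y$ satisfies $\Pi X_0\Pi=0$. Since $\chi\,\odot$ acts on symbols by convolution in $\tau$,
\[
\|\Pi^\flat(\chi\odot X_0)\Pi^\flat\|\le\|X_0\|\int_{|\tau|\ge\mu''/2}|\hat\chi(\tau)|\,d\tau\le\delta^2.
\]
Moreover, $\chi\odot J_2=0$, and $\chi\odot Y\approx0$ by \eqref{eq:chi}. Thus $\Pi^\flat(\chi\odot X)\Pi^\flat\approx0$. On the other hand, $\|X\|_{\mu'}\le1$ by Proposition \ref{prop:high}. By \eqref{eq:W}, \eqref{eq:par2}, and \eqref{eq:chi} we get $\chi\odot X\approx\Pi^\flat(\chi\odot X)\Pi^\flat$. Altogether,
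\[
\|\chi\odot X\|\le\delta\lambda^{-1+o(1)}\le\delta\lambda^{-1/2}=\delta_{j+1}
\]
for large $j$. Proposition \ref{prop:step} is proved. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Nonuniqueness in a half-space}

\begin{proof}[Proof of Theorem \ref{thm:half}]
By scaling we may assume that $T=1$. Every admissible layer $v$ at stage $j$ satisfies
\[
\|v\|+\|v\|_{C^N}\le C_N\lambda_j^{2N+2-cj}\qquad\text{for all }N.
\]
These bounds are summable in $j$. Fix $j_0$ so large that Propositions \ref{prop:high} and \ref{prop:step} hold for $j\ge j_0$, and that $\supp q_0\subset\{r>\rho_{j_0}+\ell_{j_0}\}$. We also require that the terms $C\beta_1$ of Proposition \ref{prop:high}, for $j\ge j_0$, add up to less than $1/32$. Finally, we require that the sum of any admissible layers of the stages $j\ge j_0$ has norm at most $1/4$ and lies in a given small neighborhood of zero in $C_b^\infty$.

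\emph{Step 1: The initial potentials.} Let $q_*=\sum_kq_{*,k}(r)e^{\ii k\cdot w}$ be a periodization of $q_0$ in $w$, with a period so large that $q_*=q_0$ near $\supp q_0$. Since $q_0$ is Gevrey, there are $s,c,C>0$ with $\gev{q_{*,k}}_s\le C\exp(-c|k|^{1/2})$. We claim that for small $\varepsilon$
\begin{equation}\label{eq:start}
\|\cS(\varepsilon q_*,\rho_{j_0})\|_{\mu_{j_0}}\le C\varepsilon,
\end{equation}
where the constants in this step may depend on $j_0$ and $q_0$. Consider a term of \eqref{eq:S} with frequencies $k_1,\dots,k_M$ and sum $\gamma$, and let $Y=d+d'+|Z+Z'|^{1/2}$. By Lemma \ref{lem:term}, its symbol is bounded by $C(C\varepsilon)^M\exp(-cY-c\sum_a|k_a|^{1/2})$, and $\max(|\theta|,|\theta'|)\le CY^3(1+|\gamma|)$. The weight is therefore at most $C\exp(\frac c2Y+\frac c2|\gamma|^{1/2})$. Since $|\gamma|^{1/2}\le\sum_a|k_a|^{1/2}$, summation gives \eqref{eq:start}.

Set $q_{1,j_0}=\varepsilon q_*$ and $q_{2,j_0}=0$. In general we write $S_{i,j}=\cS(q_{i,j},\rho_j)$. For small $\varepsilon$, the estimates
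\begin{equation}\label{eq:ind}
\|S_{1,j}\|_{\mu_j},\ \|S_{2,j}\|_{\mu_j}\le\tfrac1{16},\qquad\|\chi_j\odot(S_{1,j}-S_{2,j})\|\le\delta_j
\end{equation}
hold for $j=j_0$, even with $1/32$ in place of $1/16$.

\emph{Step 2: The iteration.} Given \eqref{eq:ind}, let $v_{1,j},v_{2,j}$ be the layers from Proposition \ref{prop:step}, and set $q_{i,j+1}=q_{i,j}+v_{i,j}$. Then $S_{i,j+1}=\Phi(S_{i,j},v_{i,j})$. By Propositions \ref{prop:high} and \ref{prop:step} and the choice of $j_0$, \eqref{eq:ind} holds for $j+1$. The potentials $q_{i,j}$ converge in $C_b^\infty$, and in the norm $\|\cdot\|$, to potentials $q_i$ supported in $\{r\ge0\}$. They belong to $\mathcal U$ when $\varepsilon$ is small. They satisfy (1), because all the layers lie in $\{r<\rho_{j_0}\}$. In the real case they are real, and in the complex case $q_2=0$.

By continuity,
\[
\cS(q_1,0)-\cS(q_2,0)=\lim_{j\to\infty}e^{-\rho_jZ}(S_{1,j}-S_{2,j})e^{-\rho_jZ}.
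\]
By \eqref{eq:ind}, $S_{1,j}-S_{2,j}$ is within distance $\delta_j$ of the closed ideal of causal operators supported in $\{t\ge1\}$. The limit thus belongs to this ideal. By \eqref{eq:GS}, so does $G_{q_1}(r,r')-G_{q_2}(r,r')$ for all $r,r'\le0$. Since $u_i=e^tG_{q_i}(e^{-t}F)$, this proves (2).
\end{proof}

\subsection{Nonuniqueness in a bounded domain}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We translate the coordinates so that $x_*=0$ and the time interval is $(-T/2,T/2)$. Write $x_0=\varrho\omega$, with $|\omega|=1$ and $\varrho^2=R^2-T^2/4$. With $\Upsilon(t,x)=|x|^2-t^2$ we have
\[
\cH=\{\Upsilon<2\varrho\,x\cdot\omega\}.
\]
The set $\overline\Sigma$ does not meet $\cH$, because $|x-x_0|\ge R$ on $\p\Omega$. Let $\cE=\{\Upsilon>0\}$. It contains $\overline\cD$, and hence $\overline\Sigma$, because on $\overline\cD$
\[
|x|\ge\dist(0,\p\Omega)-\dist(x,\p\Omega)>T/2-(T/2-|t|)=|t|.
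\]
A causal curve with endpoints in $\cE$ stays in $\cE$.

\emph{Step 1: Inversion.} The map $\cI(t,x)=(t,x)/\Upsilon(t,x)$ is a conformal involution of $\cE$ that preserves the time orientation. Hence it preserves the causal relation on $\cE$. The Kelvin transform $u^*=\Upsilon^{-(n-1)/2}u\circ\cI$ satisfies $u^{**}=u$ and
\begin{equation}\label{eq:Kelvin}
(\Box+\Upsilon^{-2}q\circ\cI)u^*=\Upsilon^{-2}\big((\Box+q)u\big)^*\quad\text{in }\cE.
\end{equation}
We have $\cI(\cH\cap\cE)=\cE\cap\{x\cdot\omega>1/(2\varrho)\}$. Choose $r_0>1/(2\varrho)$ such that $r:=x\cdot\omega-r_0$ is positive on $\cI(\supp q_0)$. Then choose a compact neighborhood $\cN\subset\cE$ of $\overline\Sigma$ such that $r<0$ on $\cI(\cN)$. We apply Theorem \ref{thm:half} to the Gevrey function $\Upsilon^{-2}q_0\circ\cI$, with a time larger than the time extent of $\cI(\cN)$, and call the resulting potentials $\tilde q_1,\tilde q_2$.

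Let $J^+$ and $J^-$ denote the causal future and past. The set $\cN'=J^+(\cN)\cap J^-(\cN)$ is a compact subset of $\cE$ that contains $\overline\cD$. Choose a real $\psi\in C_0^\infty(\cE)$ that equals one near $\cN'$, and define
\[
q_i^\sharp=\psi\,\Upsilon^{-2}\,\tilde q_i\circ\cI\in C_0^\infty(\R^{1+n}).
\]
These potentials vanish on $\cN$. Near $\supp q_0$ we have $q_1^\sharp=\varepsilon q_0$ and $q_2^\sharp=0$.

Let $F\in C_0^\infty(\cN^{\mathrm{int}})$. We claim that the retarded solutions of $(\Box+q_i^\sharp)U_i=F$ agree on $\cN$. Let $\tilde U_i$ be the retarded solution of $(\Box+\tilde q_i)\tilde U_i=\Upsilon^{-2}F^*$. By Theorem \ref{thm:half}, $\tilde U_1=\tilde U_2$ on $\cI(\cN)$. The function $\psi\tilde U_i^*$ is supported in $J^+(\cN)$. By \eqref{eq:Kelvin}, $(\Box+q_i^\sharp)(\psi\tilde U_i^*)-F$ is supported in $J^+(\cN)\setminus\cN'$, and this set does not meet $J^-(\cN)$. Finite speed of propagation gives $U_i=\tilde U_i^*$ on $\cN$, which proves the claim.

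\emph{Step 2: Equality of the Dirichlet-to-Neumann maps.} Let $f\in C_0^\infty(\Sigma)$, and let $u$ be the corresponding solution in $Q$ for the potential $q_1^\sharp$. Extend $u$ to a smooth function $U$ on $\R^{1+n}$ that vanishes for $t\le-T/2$, and whose support in $\{t\le T/2\}$ lies in $\overline Q\cup\cN^{\mathrm{int}}$. There is $F\in C_0^\infty(\cN^{\mathrm{int}})$ that equals $(\Box+q_1^\sharp)U$ in $\{t\le T/2\}$. It vanishes in $Q$ and for $t\le-T/2$. With this source, $U_1=U$ for $t\le T/2$. Hence $U_2$ solves $(\Box+q_2^\sharp)U_2=0$ in $Q$, has zero initial data, and equals $u$ near $\Sigma$. It follows that $\Lambda_{q_1^\sharp}f=\Lambda_{q_2^\sharp}f$.

Finally, $\overline\cD\setminus\cN^{\mathrm{int}}$ is a compact subset of $Q$. Choose a real $\psi_1\in C_0^\infty(Q)$ that equals one near this set, and put $q_i=\psi_1q_i^\sharp$. Then $q_i=q_i^\sharp$ in $\cD$, so $\Lambda_{q_1}=\Lambda_{q_2}$. The cutoffs $\psi,\psi_1$ do not depend on $\tilde q_i$, so $q_i\in\mathcal U$ if $\tilde q_i$ is small enough in $C_b^\infty$. If $\tilde q_2=0$, then $q_2=0$. Theorem \ref{thm:main} follows.
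\end{proof}

\subsection{Sharpness in the ball}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) Choose $x_*\in\Omega$ with $d_*=\dist(x_*,\p\Omega)>T/2$, and a unit vector $\omega$ with $x_*+d_*\omega\in\p\Omega$. Set
\begin{equation}\label{eq:ball}
R=\frac{d_*^2+T^2/4}{2d_*},\qquad x_0=x_*+(d_*-R)\omega.
\end{equation}
Then $T/2<R<d_*$ and $(d_*-R)^2=R^2-T^2/4$. Also $B(x_0,R)\subset B(x_*,d_*)\subset\Omega$, so Theorem \ref{thm:main} applies. The open set $\cH\cap\cD$ contains the points $(T/2,x_*+(d_*-s)\omega)$ with $T^2/(4d_*)<s<T/2$. Since $q_0$ can be chosen nonzero at any given point of $\cH\cap\cD$, (a) follows.

(b) Let $T<2$ and $|\omega|=1$. We use \eqref{eq:ball} with $x_*=(1-d_*)\omega$, where now $d_*$ is any number in $[1,2-T/2)$. Then $\dist(x_*,\p\Omega)=2-d_*>T/2$, $T/2<R\le1$, and $x_0=(1-R)\omega$. Thus Theorem \ref{thm:main} applies again, and the potential is not determined at $(T/2,(1-s)\omega)$ for $T^2/(4d_*)<s<T/2$. Letting $d_*\to2-T/2$ gives the negative statements.

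For the positive statements we use three known results. Let $\Lambda_{q_1}=\Lambda_{q_2}$, and let $f$ be $q_1-q_2$ extended by zero. First, the integral of $f$ vanishes over every light ray that does not meet $\{0,T\}\times\overline\Omega$; see \cite{RR,SY}. Second, if the integrals of a compactly supported function vanish over all light rays near a given one, then its analytic wave front set contains no spacelike covector conormal to that ray \cite{St17}. Third, if a smooth real function $F$ attains its maximum over $\supp f$ at a point where $dF\ne0$, then $\pm dF$ at that point belongs to the analytic wave front set of $f$ \cite[Theorem 8.5.6]{Ho}.

Let $T\le2$. We claim that $f=0$ in $\{t(T-t)>1-|x|^2\}$. Otherwise there is $c\in(0,1)$ such that the maximum of $F=|x|^2-c(t-T/2)^2$ over $\supp f$ exceeds $1-cT^2/4>0$. At a maximum point $dF$ is spacelike, so it is conormal to some light ray. Along this ray $F$ is smallest at that point, because $c<1$. Hence $|x|>1$ where the ray meets $t=0$ and $t=T$, and the same holds for nearby rays. The three results above now contradict each other, which proves the claim.

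For $T<2$ and $t=T/2$, the claim is the positive statement in (b). For $T=2$ it gives $f=0$ in $\cD$. For $T>2$ we apply it to all subintervals of length two. This gives $f=0$ at the points of $\cD$ with $x\ne0$, and thus in all of $\cD$ by continuity.
\end{proof}

\end{document}
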